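\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\claim}[1]{\medskip\noindent\textbf{Claim #1.}}

\title[Piecewise affine maps of the interval]{Almost every piecewise affine map\\ of the interval is hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the dynamics of a typical piecewise affine map of the interval when contracting and expanding branches, of either orientation, occur together. Fix nonzero slopes $a_1,\ldots,a_n$ such that no product of them has modulus $1$. Let $f$ be given by $x\mapsto a_ix+b_i$ on $[c_{i-1},c_i)$, where $0=c_0<\cdots<c_n=1$. We prove that, for Lebesgue almost every choice of the $b_i$ and the $c_i$, the map $f$ has finitely many attracting periodic orbits and is uniformly expanding outside their basins. Hyperbolic maps therefore form an open set of full measure among piecewise affine maps of the interval, and Palis' conjecture on the finiteness of physical measures holds in this class.
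\end{abstract}

\maketitle

\section{Introduction}

A map $f:[0,1)\to[0,1)$ is \emph{piecewise affine with $n\ge2$ branches} if there are points $0=c_0<c_1<\cdots<c_n=1$ and maps $\phi_i(x)=a_ix+b_i$, $a_i\neq0$, such that $f=\phi_i$ on $I_i=[c_{i-1},c_i)$. We call $c_1,\ldots,c_{n-1}$ the \emph{cuts} of $f$. Neither continuity nor injectivity is required.

These maps are the simplest models of systems with switching (see \cite{CSR}), and two extreme cases are well understood. If every branch contracts, then the typical map is asymptotically periodic. Following Br\'emont \cite{B}, this was proved by Nogueira, Pires and Rosales for injective maps in \cite{NPR1} and without injectivity in \cite{NPR2}. If every branch expands, then almost every orbit is distributed according to one of finitely many absolutely continuous measures \cite{LaY,LiY}. This article treats the general case. There an orbit can balance contraction against expansion forever, and the question is whether such behaviour occupies a set of parameters of positive measure.

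We allow both branches at a cut. Thus an \emph{orbit} is a sequence $(x_t)_{t\ge0}$, together with an \emph{itinerary} $(i_t)_{t\ge0}$, such that $x_t\in\overline{I_{i_t}}$ and $x_{t+1}=\phi_{i_t}(x_t)$. Its \emph{derivatives} are $D_t=|a_{i_0}\cdots a_{i_{t-1}}|$. A \emph{sink} is a periodic orbit that avoids the cuts and has derivative less than $1$ over a period. We say that $f$ is \emph{hyperbolic} if it has finitely many sinks and there are $C,\chi>0$ such that every orbit either converges to a sink or satisfies $D_t\ge Ce^{\chi t}$ for all $t\ge0$.

Call $a=(a_1,\ldots,a_n)$ \emph{nonresonant} if no nonempty product of its entries, repetitions allowed, has modulus $1$. This holds for almost every $a$, and also whenever all branches contract. Let
\[
\Omega_a=\{\lambda=(b,c)\in\R^n\times\R^{n-1}\mid 0<c_1<\cdots<c_{n-1}<1,\ \phi_i(\overline{I_i})\subset(0,1)\text{ for all }i\},
\]
and let $f_\lambda$ be the map with parameter $\lambda$. Our main result is the following.

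\begin{theorem}\label{main}
Let $a$ be nonresonant. For almost every $\lambda\in\Omega_a$, the map $f_\lambda$ is hyperbolic and has at most $2(n-1)$ sinks.
\end{theorem}

The \emph{basin} of an invariant probability measure is the set of points whose orbits equidistribute towards it.

\begin{corollary}\label{palis}
For every $n$, the hyperbolic maps form an open subset of full measure of $\{(a,\lambda)\mid\lambda\in\Omega_a\}$. Each of them has finitely many ergodic invariant probability measures whose basins cover almost all of $[0,1)$, and each of these measures is either carried by a sink or absolutely continuous.
\end{corollary}

When all branches contract, hyperbolicity is asymptotic periodicity. Theorem \ref{main} is therefore the form that the theorems of \cite{NPR1,NPR2} take, for affine branches, once the contraction hypothesis is removed. Those theorems hold for fixed branches, which is no longer possible here (see Example \ref{ex}). Their extensions to higher dimension \cite{BD,GP,JL} all keep the contraction hypothesis.

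Corollary \ref{palis} is the piecewise affine case of the conjecture of Palis \cite{P} that a typical system has finitely many physical measures describing almost every orbit. Its smooth counterparts are the ``regular or stochastic'' theorem of Lyubich \cite{L} and the density of hyperbolicity due to Kozlovski, Shen and van Strien \cite{KSS}. In the quadratic family hyperbolicity fails on a set of positive measure \cite{J}, in contrast with our result.

Three further works on discontinuous maps are related to ours. Keener \cite{K} studied maps with two increasing branches. Brand\~ao, Palis and Pinheiro \cite{BPP} proved finiteness of nonperiodic topological attractors for piecewise $C^2$ maps. Drach, Staresinic and van Strien \cite{DSS} proved density of stability for the interval translation maps of \cite{BK}, whose slopes are resonant. We know of no earlier result giving almost sure hyperbolicity for arbitrarily many branches of mixed type.

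The proof has two halves. In Section 2 we show that, after a small displacement of its cuts, a non-hyperbolic map has a long approximate periodic orbit with almost no expansion. In Section 3 we show that this is a rare event, and we deduce the main results. Section 4 discusses the hypotheses.

We write $|X|$ for the Lebesgue measure of $X$, to which ``almost every'' always refers.

\section{Pseudo-cycles of non-hyperbolic maps}

Fix a nonresonant $a$ and put $\eps=10^{-3}$. We extend $I_1$ and $I_n$ to half-lines, so that $f_\lambda$ acts on $\R$ whenever $c_1<\cdots<c_{n-1}$. We have $\Omega_a\subset P_1\subset P_2$, where
\[
P_k=\{(b,c)\mid 0<c_1<\cdots<c_{n-1}<k,\ |b_i|\le2+2|a_i|\}.
\]
For a word $w=w_0\cdots w_{\ell-1}$, let $\phi_w=\phi_{w_{\ell-1}}\circ\cdots\circ\phi_{w_0}$. The slope $m(w)$ of $\phi_w$ is the \emph{multiplier} of $w$. A point $x$ \emph{follows} $w$ if $f_\lambda^t(x)\in I_{w_t}$ for $0\le t<\ell$. The points that follow $w$ form an interval. A word is \emph{primitive} if it is not a proper power. We say that $\lambda$ has a \emph{connection} if $\phi_w(c_j)=c_j$ for some cut $c_j$ and some nonempty word $w$. Such parameters lie in countably many hyperplanes.

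Given a word $w$ and points $y_t$, $t\in\Z/\ell\Z$, put $z_t=\phi_{w_{t-1}}(y_{t-1})$. Let $K_t$ be the closed segment, possibly a point, with endpoints $z_t$ and $y_t$. We call $|K_t|$ the \emph{jump} at time $t$. The \emph{error} at time $t$ is
\[
e_t=\sum_{k=1}^{\ell}|K_{t-k}|\,|a_{w_{t-k}}\cdots a_{w_{t-1}}|.
\]
The components of $\R\setminus\bigcup_tK_t$ are the \emph{gaps}. A gap is a \emph{window} if it contains a cut or is unbounded, and is \emph{ordinary} otherwise. For $0<\theta<1$, these data form a \emph{$\theta$-pseudo-cycle} of $\lambda$ if:
\begin{itemize}
\item[(P1)] the $K_t$ are pairwise disjoint subsets of $[0,1]$, and $K_t$ lies in the interior of $I_{w_t}$;
\item[(P2)] if $z_t\ne y_t$, then $z_t$ is an endpoint of a window;
\item[(P3)] every window adjacent to $K_t$ has length at least $\theta e_t$;
\item[(P4)] $|m(w)|\le1+\eps$.
\end{itemize}
Let $X_N(\theta)$ be the set of $\lambda\in P_1$ that have a $\theta$-pseudo-cycle with primitive word of length at least $N$ and with all errors at most $1/N$. It is a countable union of semialgebraic sets.

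For $X\subset P_1$ and $\lambda=(b,c)$, let $MX(\lambda)$ be the supremum, over all boxes $Q\ni c$, of the proportion of $c'\in Q$ with $(b,c')\in X$. Here a box is a product of compact intervals, any of which may be a point.

The first half of the proof is the following.

\begin{theorem}\label{first}
There exists $\theta=\theta(n)>0$ with the following property. If $\lambda\in\Omega_a$ has no connection and $f_\lambda$ is not hyperbolic, then $MX_N(\theta)(\lambda)\ge\theta$ for every $N$.
\end{theorem}

As in the closing lemmas of Pugh and Ma\~n\'e (see \cite{M}), the difficulty is to choose which pieces of an orbit to close. We push a non-expanding orbit away from the cuts, by an amount adapted to its derivative, and keep one almost maximal push at each cut. We first need two lemmas. The first is a standard count (compare \cite{NP}).

\begin{lemma}\label{sinks}
For every $\lambda$, the map $f_\lambda$ has at most $2(n-1)$ sinks.
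\end{lemma}

\begin{proof}
Let $w$ be the word of a sink and $J$ the interval of points following $ww$. The increasing contraction $\phi_{ww}$ fixes an interior point of $J$, so all of $J$ has itinerary $w^\infty$. As $J\ne\R$, some iterate of an endpoint of $J$ is a cut. The points just to one side of this cut then converge to the sink.
\end{proof}

\begin{lemma}\label{primitive}
If the word $w$ of a pseudo-cycle is not primitive, then $w=vv$, where $v$ is primitive, $m(v)<-1$, and $v$ is the word of a pseudo-cycle without jumps.
\end{lemma}

\begin{proof}
Let $w=v^k$ with $k\ge2$ and $v$ primitive of length $h$. If $w_s=w_t$, then passing from $K_s,K_t$ to $K_{s+1},K_{t+1}$ preserves or reverses their order according to the sign of $a_{w_s}$. An order-preserving permutation of $K_0,K_h,K_{2h},\ldots$ is the identity. Hence $k=2$ and $m(v)<0$.

Let $H_t$ be the segment joining $y_t$ to $y_{t+h}$. There is no window between $K_t$ and $K_{t+h}$, so (P2) gives $\phi_{w_{t-1}}(H_{t-1})\supset H_t$. As $H_h=H_0$, we get $|m(v)|\ge1$, hence $m(v)<-1$, and we get a periodic orbit with word $v$ inside the $H_t$.
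\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{first}}]
The orbits in $[0,1]$ that do not converge to a sink form a compact shift-invariant space. If each of them had some $D_t>1$, compactness and Lemma \ref{sinks} would make $f_\lambda$ hyperbolic. So one of them, $(x_t)$, has bounded derivatives. After dropping its first term, it stays in a compact subset of $(0,1)$. Its itinerary is not eventually periodic. Indeed, the period would have a multiplier of modulus less than $1$, and the limiting periodic orbit would be a sink because there is no connection.

Put $\eta=\eps/(100n)$. Let $\rho>0$ be small and set $r_t=\rho D_t/\sup_{s\ge t}D_s$. Then
\[
r_t\le\rho,\qquad r_{t+1}\ge|a_{i_t}|r_t,\qquad \limsup_{t\to\infty} r_t=\rho.
\]
Define $\tilde x_0=x_0$ and $\tilde x_{t+1}=\phi_{i_t}(\hat x_t)$, where $\hat x_t$ is obtained from $\tilde x_t$ as follows. If $\tilde x_t$ lies in $I_{i_t}$ at distance at least $(1-\eta)r_t$ from the cuts, let $\hat x_t=\tilde x_t$. Otherwise let $c_j$ be the endpoint of $I_{i_t}$ at which this condition fails, let $\sigma=\pm1$ point from $c_j$ into $I_{i_t}$, and let $\hat x_t=c_j+\sigma r_t$. In that case we call $t$ a \emph{stop at $c_j$ with sign $\sigma$}.

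If $|\tilde x_t-x_t|\le r_t$ and $t$ is a stop, then
\begin{equation}\label{stop}
0\le\sigma(x_t-c_j)<(2-\eta)r_t,\qquad -r_t\le\sigma(\tilde x_t-c_j)<(1-\eta)r_t,
\end{equation}
so $|\hat x_t-x_t|\le r_t$. By induction, $\tilde x_t$ and $\hat x_t$ are always within $r_t$ of $x_t$, and \eqref{stop} holds at every stop.

\claim{A} There are infinitely many stops.

Otherwise, for all large $s$, every point at distance less than $(1-\eta)r_s$ from $\hat x_s$ has itinerary $i_si_{s+1}\cdots$. There are large $s<t$ with $r_s>\rho/2$ and $|\hat x_s-\hat x_t|<\rho/4$. So $(i_t)$ is eventually periodic, a contradiction. This proves Claim A.

\medskip
For each cut $c_j$ at which a stop occurs, let $g_j$ be the supremum of $r_t$ over the stops at $c_j$. Choose such a stop $s_j$ with $r_{s_j}\ge(1-\eta^2)g_j$, and let $\sigma_j$ be its sign. The next stop occurs at some time $s_j+N_j$ and some cut $c_{j'}$. Let $V$ be a cycle of the map $j\mapsto j'$.

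Near $c_j$ we use the coordinate $\xi_j(x)=\sigma_j(x-c_j)/g_j$. Let $\psi_j$ be the composition of the $N_j$ branches used between the two stops, written from the coordinate $\xi_j$ to the coordinate $\xi_{j'}$. Let $v_j=\xi_j(\hat x_{s_j})$. Then
\begin{equation}\label{psi}
1-\eta^2\le v_j\le1,\qquad|\psi_j(v_j)|\le1,\qquad|\psi_j'|\le(1-\eta^2)^{-1}.
\end{equation}
Take a point $p_0$ with $1\le\xi_j(p_0)\le1+\eta/10$, and let $p_1,\ldots,p_{N_j}$ be its successive images under these branches. We call this a \emph{strand}. We give $p_t$ the \emph{size} $h_t=g_jD_{s_j+t}/D_{s_j}$. Then $h_t\le r_{s_j+t}/(1-\eta^2)\le2\rho$, and $|p_t-\hat x_{s_j+t}|\le\eta h_t/5$ for $t<N_j$. So the strand is a piece of a true orbit, and
\begin{equation}\label{margin}
|p_t-c_k|\ge(1-2\eta)h_t\quad\text{for all $k$ and all $t<N_j$},\qquad h_{N_j}\le(1+\eta)g_{j'}.
\end{equation}

\claim{B} Either $\lambda$ has a pseudo-cycle without jumps passing within $2\rho$ of a cut, or there are $u_j\in[1,1+\eta/10]$, $j\in V$, such that $-1-\eta/4\le\psi_j(u_j)\le u_{j'}$.

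Number the elements of $V$ periodically by $i=0,1,2,\ldots$, with period $k\le n$. Put $u_0=1$ and $u_{i+1}=\max\{1,\psi_i(u_i)\}$. By \eqref{psi}, for $i\le2k$ we have
\[
u_i\le1+4n\eta^2\le1+\eta/10,\qquad|\psi_i(u_i)-\psi_i(v_i)|\le\eta/4.
\]
If $u_i=u_{i+k}=1$ for some $1\le i\le k$, then $u_i,\ldots,u_{i+k-1}$ are the required numbers.

Suppose not. Then $\psi_i(v_i)>1-\eta/4$ for every $i$. By \eqref{stop}, the stop $s_i+N_i$ has sign $-\sigma_{i+1}$. So $\zeta_i=\xi_i(x_{s_i})$ satisfies $\psi_i(\zeta_i)\le0$, and hence $|v_i-\zeta_i|>1-\eta$. By \eqref{stop} again, $0\le\zeta_i<v_i$. In particular $\psi_i$ is increasing.

From $u_k\ge u_0$ we now get $u_{i+k}\ge u_i$, so $u_{i+k}>1$ for $1\le i\le k$. Therefore $u_{i+1}=\psi_i(u_i)$ for $k\le i<2k$, and $u_{2k}\ge u_k$. Thus $\psi_i([\zeta_i,u_i])\supset[0,u_{i+1}]$ for these $i$. Both endpoints of $[\zeta_i,u_i]$, and so all its points, have orbits using the branches of $\psi_i$. This cycle of coverings yields a periodic orbit. It avoids the cuts because there is no connection, and it satisfies (P4) by \eqref{psi}. This proves Claim B.

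\medskip
From now on assume the second alternative, and start the $j$th strand at coordinate $u_j$. For $k\in V$, call a point $p_t$ of a strand, $0<t<N_j$, a \emph{$k$-record} if $-2\le\xi_k(p_t)\le-1$ and no earlier point of that strand lies in the closed segment joining $p_t$ to $c_k$.

\claim{C} Either $\lambda$ has a $\frac12$-pseudo-cycle with errors at most $2\rho$ passing within $2\rho$ of a cut, or the sizes of the $k$-records of each strand add up to at most $6g_k/\eps$, for each $k\in V$.

Let $p_s,p_t$, $s<t$, be consecutive $k$-records. Suppose that $|p_s-p_t|\le h_s$ and $h_t\le(1+\eps)h_s$. Close up $p_s,\ldots,p_{t-1}$ with a single jump, from $p_t$ back to $p_s$. These points are distinct, since $p_t$ is new, and none of $p_{s+1},\ldots,p_{t-1}$ lies between $p_s$ and $c_k$. This gives (P1) and (P2). The error at each of $p_{s+1},\ldots,p_t$ is at most its size, so \eqref{margin} gives (P3). The multiplier has modulus $h_t/h_s$, so (P4) holds.

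If there is no such pair, then $\eps h_s\le h_t-h_s+2|p_s-p_t|$ for all consecutive records. The records are monotone in an interval of length $g_k$, and each has size at most $3g_k$. Summing proves Claim C.

\medskip
Assume the second alternative once more. For $k\in V$, move the cut $c_k$ to a point $c_k'$ with $-1-2\eta\le\xi_k(c_k')\le-1-\eta$. Keep the other cuts fixed. Put $\theta_1=\eps\eta/(24n^2)$. By Claim C, for at least half of these $c'$, every $k$-record of size $h$ is at distance at least $\theta_1h$ from $c_k'$, for every $k\in V$, and no $c'_k$ is a point of a strand.

\claim{D} For these $c'$, the parameter $(b,c')$ has a $\theta_1/(4n)$-pseudo-cycle with errors at most $8n\rho$ passing within $2\rho$ of some $c_k$.

Let $U_k=\{x\mid\xi_k(c_k')<\xi_k(x)\le u_k\}$. Truncate each strand at its first positive time in $\bigcup_{k\in V}U_k$. This time exists by Claim B. Sending $j$ to the index of the set $U_k$ where the $j$th strand now ends gives a map $V\to V$. Keep only the strands belonging to one cycle of this map. Join them by jumping, inside each $U_k$, from the end of one strand to the start of the next.

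Points outside the $U_k$ use the same branch for $c'$ as for $c$, and $U_k$ lies in a single interval of the new partition. Two intermediate points cannot coincide, because they would reach the same $U_k$ after the same number of steps. Each $U_k$ contains at most one segment $K_t$, whose endpoint $z_t$ faces $c_k'$. So (P1) and (P2) hold.

By \eqref{margin}, a strand ending in $U_k$ has final size at most $(1+5\eta)g_k$. So $|m(w)|\le(1+5\eta)^n\le1+\eps$. Jumps in $U_k$ are at most $3g_k$, so $e_t$ is at most $4n$ times the size of $z_t$.

For (P3) it remains to see that, if $K_t$ is adjacent to a window, then its distance to the cuts in that window is at least $\theta_1$ times the size of $z_t$. This follows from \eqref{margin} and Claim B, unless the cut is some $c_k'$ and $z_t$ is a point with $-2\le\xi_k(z_t)\le-1$ that is not the last of its untruncated strand. In that case $z_t$ is either the first point of its strand in $U_k$, or the point of the pseudo-cycle nearest to $c_k'$ on the other side of $c_k'$. Either way it is a $k$-record. This proves Claim D.

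\medskip
The pseudo-cycles of Claims B, C and D have jumps at most $3\rho$ and pass within $2\rho$ of a cut of $\lambda$. As $\lambda$ has no connection, their lengths tend to infinity as $\rho\to0$, uniformly in $c'$. By Lemma \ref{primitive} we may take their words primitive. So, given $N$, either $\lambda\in X_N(\theta)$, or $X_N(\theta)$ occupies a proportion at least $\frac12(\eta/4)^n$ of the box $\prod_{k\in V}[c_k-2g_k,c_k+2g_k]$. Here $\theta=\min\{\theta_1/(4n),\frac12(\eta/4)^n\}$.
\end{proof}

\section{Long pseudo-cycles are rare}

We keep the notation of Section 2. The second half of the proof is the following.

\begin{theorem}\label{second}
For every $\theta$, we have $|X_N(\theta)|\to0$ as $N\to\infty$.
\end{theorem}

We close a pseudo-cycle by a change of parameter that need not be small. We then show that $\lambda$ lies in a bounded dilate of a convex set of parameters on which the dynamics is simple: either there is a long sink, or the orbits of one cut are trapped in a return map with two branches. These convex sets have small total measure, and so do their dilates. We begin with five lemmas.

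\begin{lemma}\label{maximal}
If $X_1\supset X_2\supset\cdots$ are measurable subsets of $P_1$ with null intersection, then $MX_N\to0$ almost everywhere.
\end{lemma}

\begin{proof}
The function $MX_N$ is bounded by a finite sum of compositions of one-dimensional Hardy--Littlewood maximal operators applied to the indicator of $X_N$. These operators are bounded on $L^2$, and $MX_N$ decreases with $N$.
\end{proof}

For a bounded convex set $T$ of parameters and $C\ge1$, let $T^C=T+C(T-T)$.

\begin{lemma}\label{dilate}
We have $|T^C|\le C'|T|$, where $C'$ depends only on $C$ and $n$. If $(1-\tau)\lambda^*+\tau\lambda\in T$ for all $\tau$ in a subinterval of $[0,1]$ of length greater than $1/C$, then $\lambda\in T^C$.
\end{lemma}

\begin{proof}
The set $T^C$ lies in a translate of $(C+1)(T-T)$, and $|T-T|\le\binom{2d}{d}|T|$ in dimension $d$, by \cite{RS}. The second assertion is immediate.
\end{proof}

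For a cut $c_j$, the \emph{itinerary of $c_j^-$} (respectively $c_j^+$) is the infinite word each of whose prefixes is followed by all points sufficiently close to $c_j$ on the left (respectively right). A \emph{cylinder of depth $k$ at $c_j$} is the set of $\lambda\in P_2$ for which the first $k$ letters of both itineraries are prescribed. Cylinders are convex, since they are defined by linear inequalities. Two cylinders at the same cut are nested or disjoint. We call a cylinder of depth $k$ \emph{trapping} if one of the two itineraries has both of these properties:
\begin{itemize}
\item[(T1)] it has a prefix, of length between $k/4$ and $k$, whose multiplier has modulus in $[1/2,2]$;
\item[(T2)] for almost every parameter in the cylinder, its derivatives tend to $0$ or to $\infty$.
\end{itemize}

\begin{lemma}\label{cylinders}
For every $C$, almost every $\lambda$ lies in $S^C$ for only finitely many trapping cylinders $S$.
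\end{lemma}

\begin{proof}
Fix a cut and one of its sides. Let $Z_N$ be the union of the corresponding trapping cylinders of depth at least $N$. By (T1) and (T2), $\bigcap_NZ_N$ is null, so $|Z_N|\to0$. The maximal cylinders in this union are disjoint, and $S\subset\tilde S$ implies $S^C\subset\tilde S^C$. So the union of the dilates has measure at most $C'|Z_N|$.
\end{proof}

Let $Y_N(\delta)$ be the set of $\lambda\in P_1$ for which there are a primitive word $v$ of length $|v|\ge N$ and an interval $J\subset[-1,2]$ of length $\delta$ such that every $x\in J$ follows $vv$ and satisfies $|\phi_{vv}(x)-x|\le\delta/10$.

\begin{lemma}\label{wide}
For every $\delta>0$, the set $\bigcap_NY_N(\delta)$ is empty.
\end{lemma}

\begin{proof}
Otherwise some $\lambda$ has two such pairs with $|J\cap J'|>\delta/2$ and $|v'|>2|v|$. The midpoint $x$ of $J\cap J'$ and the point $f_\lambda^{2|v|}(x)$ both lie in $J'$. So $v'v'$ has period $2|v|$. By the theorem of Fine and Wilf \cite{FW}, a word with periods $p,q$ and length at least $p+q$ has period $\gcd(p,q)$. Hence $v'$ is not primitive, a contradiction.
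\end{proof}

Consider now a pseudo-cycle whose word $w$ is primitive and uses all $n$ letters. Each bounded window then contains exactly one cut, and each cut lies in a bounded window. Let $G$ be an ordinary gap, lying between $K_s$ and $K_t$, and let $a_G$ be the slope on $G$. Write $G\to G'$ if the gap $G'$ lies between $K_{s+1}$ and $K_{t+1}$. By (P2), the endpoints of $G$ are $y_s$ and $y_t$. Therefore
\begin{equation}\label{super}
|a_G|\,|G|\ge\sum_{G\to G'}|G'|.
\end{equation}
For any intercepts $b'$, let $x_t(b')$ be the unique solution of $x_{t+1}=a_{w_t}x_t+b'_{w_t}$, $t\in\Z/\ell\Z$. It is linear in $b'$. If $G$ is a gap with $K_s$ on its left and $K_t$ on its right, let $L_G(b')=x_t(b')-x_s(b')$. The next lemma is in the spirit of the construction of piecewise linear models from transition matrices (see \cite{MT}).

\begin{lemma}[Closing]\label{closing}
\emph{(i)} If $L_G(b')>0$ for all bounded windows $G$, then $L_G(b')>0$ for all bounded gaps $G$.

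\emph{(ii)} Choose numbers $0<L_G^*\le2|G|$ for the bounded windows. Then there is $b^*$ such that $L_G(b^*)=L_G^*$ for these windows and $x_t(b^*)\in[0,2]$ for all $t$.
\end{lemma}

\begin{proof}
From every ordinary gap, some path of arrows leads to a window. Otherwise there would be no cut between $K_{s+k}$ and $K_{t+k}$ for any $k$, and $w$ would not be primitive.

Write \eqref{super} as $\mathbf u\ge E\mathbf u+F\mathbf v$. Here $\mathbf u$ and $\mathbf v$ list the lengths of the ordinary gaps and of the bounded windows, and $E,F$ are nonnegative matrices. The series $\sum_kE^kF\mathbf v$ is bounded by $\mathbf u$, and its sum has positive entries by the previous paragraph. Applying $E^k$ to this sum gives a tail of the series. So $E$ has spectral radius less than $1$.

The numbers $L_G(b')$ satisfy \eqref{super} with equality. Their values on ordinary gaps are thus obtained from their values on windows by applying $\sum_kE^kF$. This proves (i).

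For (ii), define lengths for the ordinary gaps by the same formula. They are positive and at most twice the original ones. Place points $x_t^*$, starting from $0$, in the order of the $K_t$ and with these gaps. Equality in \eqref{super} says that $x^*_{t+1}-a_{w_t}x^*_t$ depends only on the letter $w_t$. This defines $b^*$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{second}}]
We sort multipliers into three classes:
\[
\text{I: }-1<m\le1-\eps,\qquad\text{II: }-1-\eps\le m<-1,\qquad\text{III: }1-\eps<m\le1+\eps.
\]
Accordingly $X_N(\theta)=X^{\rm I}_N(\theta)\cup X^{\rm II}_N(\theta)\cup X^{\rm III}_N(\theta)$. For the classes I, II and III in turn, we show that the intersection over $N$ is null, for all $\theta$ and all nonresonant slope vectors.

It suffices to treat words that use all the letters. Indeed, delete the unused branches, and keep only the right endpoint of each used interval other than the last. This is one of finitely many coordinate projections of the parameter. It preserves $\theta$-pseudo-cycles, and preimages of null sets under it are null.

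\claim{E} The set $\bigcap_NX^{\rm I}_N(\theta)$ is null.

Let $T_w\subset P_2$ be the convex set of parameters having a sink with word $w$. By Lemma \ref{sinks}, the sum of $|T_w|$ over primitive words, taken up to cyclic permutation, is finite. By Lemma \ref{dilate} and the Borel--Cantelli lemma, it suffices to show that a $\theta$-pseudo-cycle of class I with word $w$ forces $\lambda\in T_w^C$, with $C=C(\theta)$.

From $x_{t+1}(b)-z_{t+1}=a_{w_t}(x_t(b)-y_t)$ we get
\[
|x_t(b)-z_t|\le\frac{e_t}{1-m(w)}\le\frac{e_t}{\eps}.
\]
Apply Lemma \ref{closing}(ii) with $L_G^*=|G|$ and put each cut at the midpoint of its window. This gives $\lambda^*\in P_2$.

Let $G$ be a bounded window containing the cut $c_j$, with $K_s$ on its left. The linear function $c_j-x_s$ of the parameter equals $|G|/2$ at $\lambda^*$. By (P3), it is at least $-|G|/(\theta\eps)$ at $\lambda$. So it is positive at $(1-\tau)\lambda^*+\tau\lambda$ for $0\le\tau\le\theta\eps/4$. The same holds on the right of $G$. By Lemma \ref{closing}(i), these parameters belong to $T_w$. This proves Claim E.

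\medskip
Now consider a $\theta$-pseudo-cycle of class II or III. Put $D_t=|a_{w_0}\cdots a_{w_{t-1}}|$ for $0\le t<\ell$ and extend $D_t$ periodically. The multiplier from time $s$ to time $t$, where $s\le t\le s+\ell$, has modulus $D_t/D_s$ times a factor in $[1-\eps,1+\eps]$. Let
\[
\kappa=\min\{|G|/D_t\mid G\text{ is a bounded window adjacent to }K_t\},\qquad\mu=\sum_t|K_t|/D_t.
\]
Then $e_t$ equals $\mu D_t$ times such a factor, and (P3) gives
\begin{equation}\label{mu}
\mu\le2\kappa/\theta.
\end{equation}

\claim{F} Every gap adjacent to $K_t$ has length at least $0.99\,\kappa D_t$.

Call a pair consisting of some $K_t$ and one of its two sides a \emph{flank}. The branches permute the flanks, in cycles of length $\ell$ or $2\ell$. If the gap $G$ at a flank is ordinary, then $G\to G'$, where $G'$ is the gap at the next flank. So if the cycle of a flank of $K_t$ meets a window, \eqref{super} shows that its gap has length at least $(1+\eps)^{-2}\kappa D_t$.

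Consider a cycle of flanks that meets no window. The ratios $|a_G||G|/|G'|$ along it are at least $1$, and their product is at most $(1+\eps)^2$. So each ratio is less than $2$. Suppose both flanks of some gap lie on such cycles. Then \eqref{super} shows that only one arrow leaves this gap, and that it leads to a gap of the same kind. No window could be reached, which is impossible.

Now take a time $s$ minimizing $D_s$, and a gap met by our cycle at time $s$. The other flank of this gap lies on a cycle that meets a window. So the gap has length at least $(1+\eps)^{-2}\kappa D_s$. Pulling back along our cycle gives the bound $(1+\eps)^{-4}\kappa D_t$ at each time $t$. This proves Claim F.

\medskip
Fix a window that attains $\kappa$. Let $W$ be its length and let $c_*$ be its cut. Let $K_p$ and $K_q$ be its left and right neighbours, so that $W=\kappa\max\{D_p,D_q\}$. Let $A$ be the word read from time $p$ to time $q$, and $B$ the word read from time $q$ to time $p$. Then $AB$ is a cyclic permutation of $w$.

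Fix the class, II or III, and assume that the earlier classes have been treated. By Lemmas \ref{maximal} and \ref{wide}, almost every $\lambda$ has these properties:
\begin{itemize}
\item[(G1)] it has no connection;
\item[(G2)] $MY_N(\delta)(\lambda)\to0$ for every rational $\delta>0$;
\item[(G3)] $MX^{\bullet}_N(\theta/10)(\lambda)\to0$ for each earlier class $\bullet$.
\end{itemize}
Suppose that such a $\lambda$ has a sequence of $\theta$-pseudo-cycles of the given class, with primitive words, with $\ell\to\infty$ and $\max_te_t\to0$. We will show that $\lambda$ lies in the null set of Lemma \ref{cylinders}.

\claim{G} Along the sequence, $\kappa\max_tD_t\to0$.

Otherwise, along a subsequence, there are times $s$ with $\kappa D_s\ge10\delta$ for a fixed rational $0<\delta<1$. Since $\mu D_s\to0$, we have $\mu/\kappa\to0$. Move each cut anywhere in the middle half of its window. By Claim F, each $K_t$ is then at distance at least $\kappa D_t/4$ from the cuts.

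Let $J$ be the interval of length $\delta$ centred at $y_s$, and $v$ the cyclic permutation of $w$ starting at time $s$. For two periods, the images of $J$ stay within $(0.06\kappa+3\mu)D_t$ of $y_t$. So eventually $J$ follows $vv$. Also $|\phi_{vv}(x)-x|\le2\eps\delta+3\mu D_s$ on $J$. Hence $MY_\ell(\delta)(\lambda)\ge2^{-n}$ eventually, against (G2). This proves Claim G.

\claim{H} Eventually, neither $m(A)$ nor $m(B)$ belongs to an earlier class.

Suppose that $m(A)$ does, the other case being its mirror image. Then $|m(A)|\le1+\eps$, so $\kappa D_p\ge0.99W$. Consider the points $c'_*$ to the right of $K_q$, outside $\bigcup_tK_t$, such that the gaps fill less than $W/4$ of the interval between $K_q$ and $c_*'$. They form a set of measure $W/4$.

By Claim F, each $K_t$ between $K_q$ and $c'_*$ has $\kappa D_t\le W/3$. By \eqref{mu}, it follows that $c_*'-y_p\le4W/\theta$. This tends to $0$ by Claim G. So replacing $c_*$ by $c_*'$ eventually gives a parameter in $P_1$.

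Let $q'$ be the first time after $p$ with $K_{q'}\subset(c_*,c_*')$. It comes no later than $q$. Keep only $y_p,\ldots,y_{q'-1}$, and close them up by a jump from $z_{q'}$ to $y_p$. The segment $[y_p,z_{q'}]$ replaces $K_p$. It meets no other remaining $K_t$, and $z_{q'}$ faces $c_*'$. So (P1) and (P2) hold.

The new jump is at most $5\kappa D_p/\theta$. So the new errors at the times $p<t\le q'$ are at most $8\kappa D_t/\theta$. The new gaps contain the corresponding old ones, so Claim F gives (P3) with constant $\theta/10$. The new multiplier is $m(A)$ if $q'=q$, and has modulus less than $1/2$ otherwise. It belongs to an earlier class, and the new word is primitive by Lemma \ref{primitive}.

By Claim G, the new errors and jumps tend to $0$, and $y_p$ approaches a cut. By (G1), the new length tends to infinity, uniformly in $c_*'$. The points $c_*'$ occupy a proportion at least $\theta/16$ of $[c_*,c_*+4W/\theta]$. This contradicts (G3) and proves Claim H.

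\medskip
It follows that $|m(A)|$ and $|m(B)|$ exceed $1-\eps$, so both are within $3\eps$ of $1$. The two multipliers cannot both be negative: $w$ would be of class III, and the one of smaller modulus would be of class I or II. Up to mirror image, two cases remain:
\[
\text{(a)}\ \ m(A)>0,\ m(B)>0;\qquad\text{(b)}\ \ m(A)>0,\ m(B)<-1,\ m(AB)<-1.
\]

Apply Lemma \ref{closing}(ii), keeping the length $W$ of the chosen window and doubling the other bounded windows. Write $x_t^*=x_t(b^*)$. Put the cut $c_*$ at $x_p^*+W/2$ in case (a) and at $x_p^*+2W/5$ in case (b). Put the other cuts at the midpoints of their windows. This defines $\lambda^*\in P_2$.

The proof of Claim F applies to the points $x_t^*$. So $x_t^*$ is at distance at least $0.99\kappa D_t$ from every cut of $\lambda^*$, except for the distances from $x_p^*$ and $x_q^*$ to $c_*$. For $0\le\tau\le\tau_0=10^{-4}\theta$, let
\[
\lambda^\tau=(1-\tau)\lambda^*+\tau\lambda,\qquad x_t^\tau=(1-\tau)x_t^*+\tau y_t.
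\]
The points $x_t^*$ and $y_t$ lie on the same side of corresponding cuts. Hence, with the same two exceptions, $x_t^\tau$ is at distance at least $0.9\kappa D_t$ from the cuts of $\lambda^\tau$. The jumps of $(x_t^\tau)$ for $\lambda^\tau$ are $\tau|K_t|$. By \eqref{mu}, the images along $A$ of a point within $0.7W$ of $x_p^\tau$ stay within $0.8\kappa D_t$ of $x_t^\tau$. The same holds along $B$, starting near $x_q^\tau$.

In the coordinate $(x-x_p^\tau)/W$ we therefore have the following picture for $\lambda^\tau$, where $\approx$ means equality up to $0.01$:
\begin{equation}\label{picture}
\begin{aligned}
&\text{every $x\in[-0.6,c_*)$ follows $A$, and }\phi_A(x)\approx x+1;\\
&\text{every $x\in[c_*,1.6]$ follows $B$, and }\phi_B(x)\approx\pm(x-1).
\end{aligned}
\end{equation}
In case (a) the sign is $+$ and $c_*\approx0.5$. In case (b) it is $-$ and $c_*\approx0.4$. Case (a) is a renormalization of Lorenz type (see \cite{GS}).

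\claim{I} In case (a), some trapping cylinder of depth $2\ell$ contains $\lambda^\tau$ for all $\tau$ in an interval of length at least $2^{-12}\tau_0$.

Let $\alpha=\phi_A(c_*)-c_*$ and $\beta=c_*-\phi_B(c_*)$. By \eqref{picture}, the itineraries of $c_*^\pm$ for $\lambda^\tau$ are concatenations of the blocks $A$ and $B$, with no three consecutive blocks equal. That of $c_*^+$ begins with $BA$. That of $c_*^-$ begins with $ABAB$ or $ABBA$. Six blocks determine the first $2\ell$ letters. So the segment meets at most $2^{12}$ cylinders of depth $2\ell$ at $c_*$, each in an interval. We check that any such cylinder $S$ is trapping. The prefix $AB$ gives (T1).

Take any parameter in $S$. Then $\alpha,\beta>0$, the interval $(c_*-\beta,c_*)$ follows $A$, and $(c_*,c_*+\alpha)$ follows $B$. The prefix $ABAB$ gives
\[
m(B)\alpha\le\beta\quad\text{and}\quad m(A)(\beta-m(B)\alpha)\le\alpha,
\]
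whereas the prefix $ABBA$ gives
\[
\beta\le m(B)\alpha\quad\text{and}\quad m(B)(m(B)\alpha-\beta)\le\beta.
\]
In both cases $\alpha/3\le\beta\le3\alpha$. Hence $\phi_A(x)>x$ on $[c_*-\beta,c_*]$ and $\phi_B(x)<x$ on $[c_*,c_*+\alpha]$. So these two branches map $J=[c_*-\beta,c_*+\alpha]$ into itself. The itinerary of $c_*^-$ is then a concatenation of $A$ and $B$ in which both occur infinitely often.

If $m(A)$ and $m(B)$ lie on the same side of $1$, (T2) is clear. Otherwise suppose, by symmetry, that $m(A)<1$. The fixed point $\zeta=c_*+\alpha/(1-m(A))$ of $\phi_A$ lies to the right of $J$. So $h(x)=\zeta-x$ is positive on $J$, and
\[
h(\phi_A(x))=m(A)h(x),\qquad h(\phi_B(x))=m(B)h(x)+\zeta-\phi_B(\zeta).
\]
In the metric $dx/h(x)$, the branch $\phi_A$ is an isometry. The branch $\phi_B$ is a uniform contraction or a uniform expansion, unless $\phi_B(\zeta)=\zeta$. That equality would give $\phi_{AB}=\phi_{BA}$, which is a linear condition on the intercepts. The condition fails at $b^*$, where the two maps have the distinct unique fixed points $x_p^*$ and $x_q^*$. So it fails almost everywhere. This gives (T2) and proves Claim I.

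\claim{J} In case (b), one trapping cylinder of depth at least $2\ell$ contains $\lambda^\tau$ for all $0\le\tau\le\tau_0$.

Write $v=AB$. The decreasing maps $\phi_v$ and $\phi_B$ have repelling fixed points close to $0$ and to $0.5$, respectively. Hence $\phi_{BB}(c_*)<c_*<\phi_{vv}(c_*)$, and both values are close to $c_*$. By \eqref{picture}, the successive returns of $c_*^-$ are close to $1.4$, $-0.4$, $0.6$, $0.4$, $0.6$. Its itinerary begins with $vvBB$. Likewise, that of $c_*^+$ begins with $BBvv$. These two words have the same length, and they define a cylinder $S$. The prefix $v$ gives (T1).

Take any parameter in $S$. Then $(\phi_v(c_*),c_*)$ follows $v$, and $(c_*,\phi_B(c_*))$ follows $B$. The two prescribed words also give
\[
\phi_B(\phi_{vv}(c_*))\ge c_*\ge\phi_{BB}(c_*),\qquad\phi_v(\phi_{BB}(c_*))\le c_*\le\phi_{vv}(c_*).
\]
As $\phi_B$ and $\phi_v$ are decreasing, we get $\phi_{vv}(c_*)\le\phi_B(c_*)$ and $\phi_{BB}(c_*)\ge\phi_v(c_*)$. So the two branches $\phi_v$ and $\phi_B$ map $[\phi_v(c_*),\phi_B(c_*)]$ into itself. The itinerary of $c_*^-$ is therefore a concatenation of the expanding words $v$ and $B$. This gives (T2) and proves Claim J.

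\medskip
By Claims I and J and Lemma \ref{dilate}, $\lambda$ lies in $S^C$ for trapping cylinders $S$ of arbitrarily large depth, with $C=2^{13}/\tau_0$. By Lemma \ref{cylinders}, such $\lambda$ form a null set. This completes the proof of Theorem \ref{second}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Let $\theta$ be given by Theorem \ref{first}. By Theorem \ref{second} and Lemma \ref{maximal}, almost every $\lambda\in\Omega_a$ has no connection and satisfies $MX_N(\theta)(\lambda)\to0$. By Theorem \ref{first}, $f_\lambda$ is then hyperbolic. Lemma \ref{sinks} bounds the number of sinks.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{palis}}]
Full measure follows from Theorem \ref{main} and Fubini's theorem, once openness is known. Let $f$ be hyperbolic, and let $U$ be a small open neighbourhood of its sinks. For every nearby map, all points of $U$ converge to sinks. By compactness of the space of orbits, there are $k,k'$ such that every orbit of $f$ satisfies $D_k>2$ or $x_{k'}\in U$. This condition is open in $(a,b,c)$. Together with Lemma \ref{sinks}, it implies hyperbolicity.

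Define $g:[0,2)\to[0,2)$ as follows. On the finite union of intervals in $[0,1)$ where $D_k>2$, let $g=f^k$. Divide the rest of $[0,2)$ into finitely many short intervals and map each of them affinely onto $[1,2)$, ignoring endpoints. Then $g$ is piecewise affine and expanding. Such a map has finitely many ergodic absolutely continuous invariant probability measures, and their basins cover almost every point \cite{LaY,LiY}.

A point of $[0,1)$ whose $g$-orbit enters $[1,2)$ converges under $f$ to a sink. For the other points, the $g$-orbit is the $f^k$-orbit. Almost every such point is in the basin of one of these measures $\nu$, which is then $f^k$-invariant. Since $f^j$ has finitely many discontinuities, its $f$-orbit equidistributes towards $\frac1k\sum_{j<k}f^j_*\nu$. This measure is ergodic and absolutely continuous.
\end{proof}

\section{Final Remarks}

For piecewise contractions it is enough to choose the cuts at random \cite{NPR1,NPR2}. The next example shows that in Theorem \ref{main} the intercepts have to vary as well.

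\begin{example}\label{ex}
For $\frac15<c_1<\frac9{20}$, let
\[
f(x)=\begin{cases}2x+\frac1{10}&\text{if }x\in[0,c_1),\\[.3em] \frac x3-\frac1{15}&\text{if }x\in[c_1,1).\end{cases}
\]
\end{example}

\noindent
The slopes $2$ and $\frac13$ are nonresonant, but both branches fix $-\frac1{10}$. In the coordinate $\log(x+\frac1{10})$ they are the translations by $\log2$ and by $-\log3$. So $f$ has an invariant interval on which it is smoothly conjugate to an irrational rotation. It is not hyperbolic for any of these values of $c_1$.

Some hypothesis on the slopes is needed too, since a map whose slopes all equal $1$ is never hyperbolic. Resonant slopes are not treated here. Nor are nonlinear branches: both Lemma \ref{closing} and the convexity of cylinders depend on the branches being affine.

\end{document}
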